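\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\h}{\mathfrak h}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cov}{cov}

\begin{document}
\title{Distribution of values of irrational quadratic forms at prime points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Oppenheim conjecture in prime variables for forms of rank at least nine. If a non-degenerate irrational quadratic form in $n\ge9$ variables changes sign on the positive orthant, then its values at vectors of primes are dense in $\RR$. We also give an asymptotic formula for the number of solutions, uniform in the position of the target interval. For positive definite forms, this shows that the gaps between the values at prime vectors tend to zero.

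The proof bounds moments of the $\alpha$-function of Eskin--Margulis--Mozes along translates of unipotent orbits with many parameters. We apply this bound to copies of the form arranged along a long cycle, and obtain a mean value estimate for quadratic exponential sums with arbitrary weights.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A real quadratic form $Q$ is \emph{irrational} if no non-zero multiple of it has rational coefficients. Margulis \cite{Mar} proved Oppenheim's conjecture that $Q(\ZZ^n)$ is dense in $\RR$ when $n\ge3$ and $Q$ is non-degenerate, indefinite and irrational. We ask whether density survives when every variable is restricted to the set $\PP$ of primes.

\subsection{The Quantitative Oppenheim Conjecture}
Dani and Margulis \cite{DM} found a sharp lower bound for the number of integral vectors in a large ball at which $Q$ lies in a given interval. Eskin, Margulis and Mozes \cite{EMM} obtained the matching upper bound outside the signatures $(2,1)$ and $(2,2)$. Han, Lim and Mallahi-Karai \cite{HLM} extended their theorem to $S$-integral vectors.

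In the last two papers, the count is the average of an unbounded function over a translated orbit in a space of lattices. That function is dominated by $\alpha=\max_i\alpha_i$, where $1/\alpha_i$ is the least covolume of a sublattice of rank $i$. The decisive step is to bound a moment of $\alpha$ through a system of inequalities linking the $\alpha_i$. This is the idea that we use here.

The function $\alpha$ also controls theta sums. G\"otze \cite{Go} used the geometry of numbers in this way to prove the Davenport--Lewis conjecture: the gaps in $Q(\ZZ^n)$ tend to zero if $Q$ is positive definite and irrational and $n\ge5$. Buterus, G\"otze, Hille and Margulis \cite{BGHM} combined his approach with the inequalities of \cite{EMM}.

\subsection{Quadratic forms in prime variables}
For \emph{diagonal} irrational forms, inequalities in five or more prime variables were treated by Schwarz \cite{Schw} and Vaughan \cite{Vau}. For \emph{integral} forms, Liu \cite{Liu} counted prime solutions of $Q(x)=m$ for generic $Q$ with $n\ge10$. Zhao \cite{Zhao} treated all non-degenerate indefinite forms with $n\ge9$, and Green \cite{Gr} treated generic forms with $n=8$.

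We know of no earlier result for general irrational forms, in any number of variables. For such forms the exponential sum does not factor, and there is no reduction modulo $q$.

\subsection{Statements of results}
Throughout, $Q$ is non-degenerate and $n\ge9$. A \emph{box} is a set $\Omega=\prod_i(a_i,b_i]$ with $0\le a_i<b_i\le1$.

\begin{definition}[Counting and volume functions]
For an interval $I$, put
\begin{align*}
\mathbf N_{I,\Omega}(T)&=\#\{p\in\PP^n\cap T\Omega: Q(p)\in I\},\\
\mathbf V_{I,\Omega}(T)&=\vol\{x\in T\Omega: Q(x)\in I\}.
\end{align*}
\end{definition}

\begin{proposition}\label{volume}
There is a continuous, compactly supported function $\lambda_\Omega\ge0$ such that
\[
\mathbf V_{I,\Omega}(T)=T^{n-2}\int_I\lambda_\Omega(y/T^2)\,dy .
\]
It is positive at every value taken by $Q$ in the interior of $\Omega$.
\end{proposition}

Our main theorem requires no Diophantine condition and no condition on the signature.

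\begin{theorem}\label{main}
Let $Q$ be irrational, let $\Omega$ be a box, and fix $\eta>0$. As $T\to\infty$, uniformly in $\xi\in\RR$,
\begin{equation}\label{asym}
\mathbf N_{(\xi,\xi+\eta),\Omega}(T)=\bigl(\lambda_\Omega(\xi/T^2)+o(1)\bigr)\frac{\eta\,T^{n-2}}{(\log T)^n}.
\end{equation}
\end{theorem}

The interval may also shrink. Fix two coefficients of $Q$ whose ratio $\omega$ is irrational. Call $T$ \emph{admissible} if some convergent of $\omega$ has its denominator in $[T^{1/2},T]$. There are arbitrarily large admissible $T$. If $\omega$ is algebraic, then all large $T$ are admissible, by Roth's theorem. Put $\delta=10^{-7}$.

\begin{theorem}\label{shrink}
For irrational $Q$, formula \eqref{asym} holds uniformly in $\xi\in\RR$ and $T^{-\delta}\le\eta\le1$ as $T\to\infty$ through admissible values.
\end{theorem}

\begin{corollary}\label{dense}
\begin{enumerate}
\item The set $Q(\PP^n)$ is dense in $\RR$ if and only if $Q$ is irrational and takes both signs on $(0,\infty)^n$. In that case, for every $\xi\in\RR$, infinitely many $p\in\PP^n$ satisfy $|Q(p)-\xi|<(\max_ip_i)^{-\delta}$.
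\item If $Q$ is irrational and positive definite, then the gaps between consecutive elements of $Q(\PP^n)$ tend to zero.
\end{enumerate}
\end{corollary}

These results follow from a mean value estimate that involves neither primes nor irrationality. Write $e(x)=e^{2\pi ix}$. For functions $f_1,\dots,f_n$ on $\ZZ\cap[1,T]$, set
\[
S_f(t)=T^{-n}\sum_x f_1(x_1)\cdots f_n(x_n)\,e(tQ(x)).
\]

\begin{theorem}\label{mean}
Let $s=1-10^{-4}$. If $|f_i|\le1$ for all $i$, and $U$ is an interval of length one, then
\[
\int_U|S_f(t)|^s\,dt\ll T^{-2}.
\]
The implied constant depends only on $Q$.
\end{theorem}

Since $s<1$, a pointwise saving in $S_f$ yields a saving in $\int_U|S_f|$. We deduce Theorem \ref{mean} from a bound for $\alpha$, which needs some notation. For a real $D\times D$ matrix $B$ with singular values $\sigma_j$, put
\begin{gather*}
a_T=\begin{pmatrix}T^{-1}\mathrm{Id}&0\\0&T\,\mathrm{Id}\end{pmatrix},\qquad
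u(B)=\begin{pmatrix}\mathrm{Id}&0\\B&\mathrm{Id}\end{pmatrix},\qquad
\Lambda_T(B)=a_Tu(B)\ZZ^{2D},\\
\nu_T(B)=T^{-D}\alpha(\Lambda_T(B)),\qquad \Delta(B)=\prod_j(1+\sigma_j).
\end{gather*}
Define the height of $\theta\in\RR$ at scale $T$ by
\[
\h(\theta)=\min\{q+T^2|q\theta-a|: a,q\in\ZZ,\ q\ge1\}.
\]
For a fixed real $b\ne0$, let $E_H=\{t:\h(2bt)\le H\}$.

\begin{theorem}\label{bound}
Let $M$ be a linear map from $\RR^d$ to the $D\times D$ matrices, and let $\beta>0$ satisfy
\begin{equation}\label{hyp}
\int_{\RR^d}\Delta(M(\tau))^{-\beta/2}\,d\tau<\infty .
\end{equation}
Then, for every $\epsilon>0$,
\[
\int_{\mathcal K\cap E_H^d}\nu_T(B+M(t))^\beta\,dt\ll H^\epsilon T^{-2d},
\]
uniformly in $T\ge2$, $H\ge1$, the matrix $B$, and the translate $\mathcal K$ of $[0,1)^d$.
\end{theorem}

To pass from Theorem \ref{bound} to Theorem \ref{mean}, we split the variables into two groups and view $\int|S_f|$ as a matrix coefficient of an operator. The trace of a high power of that operator no longer contains the $f_i$. It is an average of theta sums for $2k$ copies of $Q$, glued along a cycle, in $kn$ variables.

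\begin{remark}
Each of the $2k$ parameters has to save more than $T^2$, while each of the $kn$ variables saves at most $T^{1/2}$. This is why we need $n\ge9$. We prove nothing for $n\le8$.
\end{remark}

\begin{remark}
Several further ideas are borrowed. The bilinear viewpoint appears in \cite{Liu}, and operators and their high powers are used modulo $q$ in \cite{Gr}. Lemma \ref{twopoint} is a version for subspaces of the multiplicative inequality of Bentkus and G\"otze \cite{BG}, which M\"uller \cite{Mu} and Rydin Myerson \cite{RM} applied to systems of forms. Section \ref{counting} follows Freeman's form \cite{Fr} of the Davenport--Heilbronn method, which Parsell \cite{Pa} used for linear forms in primes.
\end{remark}

\begin{remark}
We write $L=\log T$. Implied constants may depend on $Q$, $M$, $b$, and on fixed exponents and cutoff functions. They do not depend on $T$, $H$, $U$ or the $f_i$. No numerical exponent has been optimized.
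\end{remark}

\section{Preliminaries}

\subsection{Singular values and minors}
The quantity $\Delta$ makes sense for any bilinear form $A$ on a product of two Euclidean spaces. The norm of $\bigwedge^jA$ is the product of the $j$ largest singular values. Hence, in any fixed bases, $\Delta(A)$ is comparable to the largest absolute value of a minor of $A$, where the empty minor is $1$. In particular, $\Delta(A+A')\asymp\Delta(A)$ for bounded $A'$.

\begin{lemma}\label{peel}
Let $M$ be a bilinear form of rank $m$ on $\cR\times\cC$. Let $\cR'$ and $\cC'$ be subspaces of its left and right kernels. Suppose that $0<\mu<m$ or $\mu=0$. Then, uniformly in the bilinear form $A$,
\[
\bigl\|\Delta(\tau M+A)^{-1}\bigr\|_{L^{1/\mu}(\RR,d\tau)}\ll\Delta(A|_{\cR'\times\cC'})^{-1}.
\]
\end{lemma}

\begin{proof}
Choose bases, containing bases of $\cR'$ and $\cC'$, in which $M$ is an $m\times m$ identity block bordered by zeros. Let $c$ be a minor of $A|_{\cR'\times\cC'}$ of largest absolute value. It is also a minor of $\tau M+A$, which settles the case $\mu=0$.

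Adjoin to this minor the $m$ rows and columns of the identity block. The result is a polynomial $\pm c\prod_{i=1}^m(\tau-z_i)$ with $z_i\in\mathbb C$. Therefore
\[
\Delta(\tau M+A)\gg|c|\min_i\,(1+|\tau-\operatorname{Re}z_i|)^m .
\]
The claim follows because $m/\mu>1$.
\end{proof}

\subsection{Quadratic forms}
We identify $Q$ with its symmetric matrix, and write $Q(x,y)=x^{\mathsf T}Qy$. The next statement is proved in the appendix.

\begin{proposition}\label{split}
Suppose that $Q$ is not diagonal. Then there are a decomposition $\RR^n=X\oplus Y$ into coordinate subspaces, with $\dim Y=4$, and a vector $v\in X$ such that:
\begin{enumerate}
\item $Q$ does not vanish on $X\times Y$;
\item $Q$ has rank $5$ on $(X_0\oplus Y)\times(\RR v\oplus Y)$, where $X_0=\{x\in X:Q(x,v)=0\}$.
\end{enumerate}
\end{proposition}

\subsection{Exponential sums}
Besides the Siegel--Walfisz theorem, we use four known results. In the first two, $(a,q)=1$, the variable $p$ is prime, and the bounds are uniform in $\kappa\in\RR$.

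By the Vinogradov--Hua estimate \cite[Theorem 10]{Hua}, for each $A>0$ there is $\sigma>0$ such that
\begin{equation}\label{hua}
\sum_{p\le P}e(ap^2/q+\kappa p)\ll\frac P{(\log P)^A}
\qquad\text{if }\ (\log P)^\sigma<q\le\frac{P^2}{(\log P)^\sigma}.
\end{equation}
Harman \cite{Ha} showed that, if $|\theta-a/q|<q^{-2}$, then
\begin{equation}\label{harman}
\sum_{p\le P}(\log p)\,e(\theta p^2+\kappa p)\ll P^{1+\epsilon}\bigl(q^{-1}+P^{-1/2}+qP^{-2}\bigr)^{1/4}.
\end{equation}
Bourgain's restriction estimate \cite{Bo} gives, for $r>4$ and $|f|\le1$,
\begin{equation}\label{bourgain}
\int_0^1\Bigl|\sum_{1\le x\le T}f(x)e(tx^2)\Bigr|^rdt\ll T^{r-2}.
\end{equation}
Finally, for a bounded interval $I$ and $K>0$, Selberg constructed continuous integrable functions $\phi^\pm$ such that
\begin{equation}\label{selberg}
\phi^-\le\mathbf 1_I\le\phi^+,\qquad \|\phi^\pm-\mathbf 1_I\|_1=1/K,\qquad \operatorname{supp}\widehat{\phi^\pm}\subset[-K,K];
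\end{equation}
see \cite{Vaa}.

\section{The Geometry of Numbers}

\subsection{The $\alpha$-function}
Let $\Lambda\subset\RR^{2D}$ be a unimodular lattice. A subspace $V$ is \emph{$\Lambda$-rational} if it is spanned by $V\cap\Lambda$. We then write $\cov(V)$ for the covolume of $V\cap\Lambda$ in $V$, with $\cov(0)=1$. Put
\[
\alpha_i(\Lambda)=\max_{\dim V=i}\cov(V)^{-1},\qquad \alpha=\max_{0\le i\le2D}\alpha_i .
\]
We need two standard facts:
\begin{gather}
\cov(V)\cov(V')\ge\cov(V\cap V')\cov(V+V'),\label{submod}\\
\#(\Lambda\cap[-1,1]^{2D})\asymp\alpha(\Lambda).\label{lip}
\end{gather}
The first is \cite[Lemma 5.6]{EMM}. In the second, both sides are comparable to $\prod_j\max(1,1/\lambda_j)$, where the $\lambda_j$ are the successive minima.

By subdividing and taking differences, every translate of the cube in \eqref{lip} contains $O(\alpha(\Lambda))$ lattice points. Consequently
\begin{equation}\label{tail}
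\sum_{x\in\Lambda}(1+\|x\|)^{-2D-1}\ll\alpha(\Lambda).
\end{equation}
Note that $\Lambda_T(B)=\{(h/T,\,T(Bh+m)):h,m\in\ZZ^D\}$. In particular, \eqref{lip} gives $\nu_1(B)\ll1$ for every $B$.

\subsection{Heights}

\begin{lemma}\label{height}
\begin{enumerate}
\item For $\theta\in\RR$, viewed as a $1\times1$ matrix, $\nu_T(\theta)\ll1/\h(\theta)$.
\item Suppose that $B$ has distinct rows $i_1,\dots,i_r$ and distinct columns $j_1,\dots,j_r$ with $B_{i_lj_m}=0$ for $m>l$. Then $\nu_T(B)\ll\prod_l\h(B_{i_lj_l})^{-1}$.
\item The set $E_H$ is covered by intervals of length $O(H/T^2)$ whose centres are $\gg H^{-2}$ apart. Hence $|E_H\cap U|\ll H^3T^{-2}$ for every unit interval $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dirichlet's theorem gives $\h(\theta)\le2T$. Every non-zero vector of $\Lambda_T(\theta)$ has length $\gg\h(\theta)/T$. Thus $\alpha(\Lambda_T(\theta))\ll T/\h(\theta)$, which is (1). It follows that, for any $c$, only $O(T/\h(\theta))$ integers $|h|\le T$ have $\theta h+c$ within $1/T$ of $\ZZ$.

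For (2), by \eqref{lip} we must count the integral $h\in[-T,T]^D$ for which each coordinate of $Bh$ is within $1/T$ of $\ZZ$. Fix all coordinates except $h_{j_1},\dots,h_{j_r}$, and then choose these in order. Row $i_l$ leaves $O(T/\h(B_{i_lj_l}))$ choices for $h_{j_l}$.

In (3), take as centres the points $a/(2bq)$ with $q\le H$.
\end{proof}

\section{Passage to the space of lattices}\label{passage}
In this section we deduce Theorem \ref{mean} from Theorem \ref{bound}. Fix a smooth, compactly supported $w:\RR\to[0,1]$ equal to $1$ on $[-1,2]$. For a vector $z$, write $w(z)=\prod_iw(z_i)$.

\subsection{Theta sums}
The following form of Weyl differencing is as in \cite{Go,BGHM}.

\begin{lemma}\label{weyl}
Let $\psi$ be a fixed smooth, compactly supported real function on $\RR^D$. For all symmetric $B$ and all $\kappa\in\RR^D$,
\[
\Bigl|T^{-D}\sum_{z\in\ZZ^D}\psi(z/T)\,e(z^{\mathsf T}Bz+\kappa\cdot z)\Bigr|^2\ll\nu_T(2B).
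\]
\end{lemma}

\begin{proof}
Expand the square and call the two variables $z+h$ and $z$, so that $\|h\|\ll T$. By Poisson summation, the sum over $z$ is
\[
\ll T^D\sum_{m\in\ZZ^D}(1+T\|2Bh+m\|)^{-2D-1}.
\]
Now sum over $h$ and apply \eqref{tail}.
\end{proof}

\subsection{A cycle of quadratic forms}
Suppose that $Q$ is not diagonal, and take $X,Y,v,X_0$ from Proposition \ref{split}. Put
\[
k=1000,\qquad D=kn,\qquad d=2k-2 .
\]
Write $\RR^D=Z_1\oplus\dots\oplus Z_{2k}$, where $Z_j$ is a copy of $Y$ for odd $j$ and of $X$ for even $j$. Let $M_j$ be the symmetric matrix of the quadratic form
\[
(z_1,\dots,z_{2k})\longmapsto Q(z_j+z_{j+1}),\qquad z_{2k+1}=z_1 .
\]

\begin{proposition}\label{singular}
For $\gamma>6/25$,
\[
\int_{\RR^d}\Delta(\tau_1M_1+\dots+\tau_dM_d)^{-\gamma}\,d\tau<\infty .
\]
\end{proposition}

\begin{proof}
Put $\Phi(\tau)=\Delta(\sum_j\tau_jM_j)^{-1}$. For $\mu\in[0,\infty)^d$, let $\|\Phi\|_\mu$ be the iterated norm obtained by taking $L^{1/\mu_1}$ in $\tau_1$, then $L^{1/\mu_2}$ in $\tau_2$, and so on.

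By a \emph{chain} we mean two decreasing sequences of subspaces $\cR_j,\cC_j\subset\RR^D$, $0\le j\le d$, such that $\cR_j$ and $\cC_j$ lie in the left and right kernels of $M_j|_{\cR_{j-1}\times\cC_{j-1}}$. Let $m_j$ be the rank of this restriction. Restrict to $\cR_0\times\cC_0$ and apply Lemma \ref{peel} to $\tau_1,\dots,\tau_d$ in turn. This shows that $\|\Phi\|_\mu<\infty$ provided that, for each $j$, either $\mu_j<m_j$ or $\mu_j=0$. We construct two chains.

\emph{The first chain.} Put
\[
\cC_j=Z_{j+2}\oplus\dots\oplus Z_{d+1},\qquad
\cR_j=\{z: M_i(z,Z_{i+1})=0\text{ for }1\le i\le j\}.
\]
This is a chain, because $M_j$ involves only $z_j$ and $z_{j+1}$. We claim that $m_j=\dim Z_{j+1}$. It suffices to show that a relation
\[
\sum_{i=1}^dM_i(\,\cdot\,,y_{i+1})=0,\qquad y_l\in Z_l,
\]
forces all the $y_l$ to vanish.

View the $y_l$ as vectors in $\RR^n$, and put $y_l=0$ unless $2\le l\le d+1$. Write $Q=Q'+Q''$, where $Q'$ is the block diagonal part with respect to $X\oplus Y$. The $Z_l$-component of the relation reads $Q'y_l+Q''y_{l+1}=0$. Hence, for an indeterminate $\zeta$,
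\[
(\zeta Q'+Q'')\sum_l\zeta^ly_l=0 .
\]
The polynomial $\det(\zeta Q'+Q'')$ does not vanish at $\zeta=1$. So all $y_l$ are zero, as claimed. Thus $m_j=n-4\ge5$ for odd $j$, and $m_j=4$ for even $j$.

\emph{The second chain.} In $Z_l$, consider the pair of subspaces $(X_0,\RR v)$ if $l$ is even, and $(Y,Y)$ if $l$ is odd. Let $(\cR_j,\cC_j)$ be the direct sum of these pairs over $j'\le l\le d+1$, where $j'$ is the least even integer greater than $j$.

For odd $j$, the form $M_j$ vanishes on $\cR_{j-1}\times\cC_{j-1}$, since $Z_j$ is absent and $Q(X_0,v)=0$. For even $j$ it has rank $5$ there, by Proposition \ref{split}, and the summands with $l\ge j+2$ lie in its kernels. So this is a chain with $m_j=0$ for odd $j$ and $m_j=5$ for even $j$.

Let $0<\theta<1$. The two chains show that $\|\Phi\|_\mu$ is finite for
\[
\mu'=\theta\,(5,4,5,4,\dots)\qquad\text{and}\qquad\mu''=\theta\,(0,5,0,5,\dots).
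\]
Put $\mu=\frac56\mu'+\frac16\mu''$. H\"older's inequality, applied in each variable in turn, gives $\|\Phi\|_\mu\le\|\Phi\|_{\mu'}^{5/6}\|\Phi\|_{\mu''}^{1/6}$. Every entry of $\mu$ equals $25\theta/6$, and we choose $\theta=6/(25\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
If $Q$ is diagonal, use H\"older's inequality and \eqref{bourgain} with $r=ns$.

Otherwise, let $b=Q_{ij}\ne0$, where $i$ is a coordinate of $X$ and $j$ is a coordinate of $Y$. The sets $U\cap(E_H\setminus E_{H/2})$, for $H=1,2,4,\dots$, cover $U$. Let $E$ be one of them. Choose a measurable function $c$ with $|c|=1$ and $cS_f=|S_f|$. Define a finite matrix, indexed by integral $x\in X$ and $y\in Y$, by
\[
\mathcal A(x,y)=w(x/T)\,w(y/T)\int_Ec(t)\,e(tQ(x+y))\,dt .
\]
The weight $\prod f_l$ is a function of $x$ times a function of $y$, and the product of their $\ell^2$-norms is at most $T^{n/2}$. Hence $\int_E|S_f|\le T^{-n/2}\|\mathcal A\|$.

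We have $\|\mathcal A\|^{2k}\le\operatorname{tr}(\mathcal A\mathcal A^*)^k$. Expand the trace, and apply Lemma \ref{weyl} with $\psi=w^2$. This gives
\begin{equation}\label{trace}
\Bigl(\int_E|S_f|\Bigr)^{2k}\ll\int_{E^{2k}}\nu_T(B(t))^{1/2}\,dt,
\qquad B(t)=2\sum_{l=1}^{2k}(-1)^{l+1}t_lM_l .
\end{equation}

For $1\le l\le k-1$, take row $i$ in the block $Z_{2l}$ and column $j$ in the block $Z_{2l+1}$. These form a lower triangular submatrix of $B(t)$, with diagonal entries $-2bt_{2l}$. By Lemma \ref{height}(2), $\nu_T(B(t))\ll H^{-999}$ on $E^{2k}$. So on this set
\[
\nu_T(B(t))^{1/2}\ll H^{-9}\,\nu_T(B(t))^{49/100}.
\]
Fix $t_{2k-1}$ and $t_{2k}$. Since $49/200>6/25$, Proposition \ref{singular} allows us to apply Theorem \ref{bound} to the other $d$ variables, with $\beta=49/100$ and $\epsilon=1$. We integrate over the last two variables using Lemma \ref{height}(3). The right side of \eqref{trace} is then
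\[
\ll H^{-9}\cdot HT^{-2d}\cdot(H^3T^{-2})^2=H^{-2}T^{-4k}.
\]
Thus $\int_E|S_f|\ll H^{-1/1000}T^{-2}$. By H\"older's inequality,
\[
\int_E|S_f|^s\le\Bigl(\int_E|S_f|\Bigr)^s|E|^{1-s}\ll H^{3(1-s)-s/1000}\,T^{-2}.
\]
The exponent of $H$ is negative, so we may sum over $H$.
\end{proof}

\section{Counting results}\label{counting}
Put $J(\tau)=\int_\Omega e(\tau Q(x))\,dx$.

\begin{proof}[Proof of Proposition \ref{volume}]
Let $f_i$ be the indicator function of $(a_iT,b_iT]$. Then $S_f(\tau/T^2)\to J(\tau)$. Theorem \ref{mean} and Fatou's lemma give $\int_\RR|J|^s\ll1$, uniformly in $\Omega$. Also $|J|\le\vol\Omega$. So the image under $Q$ of Lebesgue measure on $\Omega$ has a continuous density $\lambda_\Omega$, and
\begin{equation}\label{thin}
\sup\lambda_\Omega\le\int_\RR|J|\ll(\vol\Omega)^{1-s}.
\end{equation}
The formula for the volume follows by scaling. At an interior point $x$ of $\Omega$ we have $\nabla Q(x)\ne0$, and the implicit function theorem gives $\lambda_\Omega(Q(x))>0$.
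\end{proof}

From now on, let
\[
S(t)=T^{-n}\sum_{p\in\PP^n\cap T\Omega}(\log p_1)\cdots(\log p_n)\,e(tQ(p)),
\qquad \h_*(t)=\max_{i,j}\h(2tQ_{ij}).
\]

\begin{lemma}\label{pointwise}
For every $A>0$ there is $C>0$ such that $S(t)\ll L^{-A}$ when $\h_*(t)>L^C$. Moreover, $S(t)\ll T^{-1/100}$ when $\h_*(t)>T^{1/10}$.
\end{lemma}

\begin{proof}
Suppose first that $\h_*(t)=\h(\theta)$, where $\theta=2tQ_{ij}$ and $i\ne j$. Fix all variables except the $i$th and the $j$th. What remains is a sum $\sum F(x)G(y)e(\theta xy)$ over $[1,T]^2$, with $|F|,|G|\le L$. By Cauchy--Schwarz, Poisson summation and \eqref{tail}, its square is
\[
\ll L^4T^2\sum_{|h|\le T}\Bigl|\sum_xw(x/T)e(\theta hx)\Bigr|\ll L^4T^4\nu_T(\theta).
\]
By Lemma \ref{height}(1), $S(t)\ll L^2\h_*(t)^{-1/2}$. This gives both claims.

Now suppose that $\h_*(t)=\h(2\theta)>H$, where $\theta=tQ_{ii}$ and $H$ is $L^C$ or $T^{1/10}$. Fixing the other variables leaves a sum of $(\log p)e(\theta p^2+\kappa p)$ over an interval. By Dirichlet's theorem, there are coprime $a,q$ with
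\[
q\le T^2H^{-1/2},\qquad |q\theta-a|<H^{1/2}T^{-2}.
\]
Then $H<\h(2\theta)\le q+2H^{1/2}$. So for large $T$ we have $q>H^{1/2}$ and $|\theta-a/q|<T^{-2}$.

If $H=T^{1/10}$, then \eqref{harman} bounds the sum by $O(T^{1-1/80+\epsilon})$. If $H=L^C$, partial summation reduces it to the sums in \eqref{hua} with $P\le T$, at the cost of a factor $O(L)$. We estimate these trivially for $P\le TL^{-A-1}$. For larger $P$, \eqref{hua} applies with exponent $A+1$ once $C$ is large enough.
\end{proof}

The next lemma removes the logarithmic losses at small heights. This is needed because irrationality alone provides no rate.

\begin{lemma}\label{minor}
For every unit interval $U$ and every $H\ge1$,
\[
\int_{U\cap\{\h_*>H\}}|S|\ll(H^{-1/5}+L^{-1})\,T^{-2}.
\]
For $H=T^{1/10}$, the integral is $O(L^nT^{-2-10\delta})$.
\end{lemma}

\begin{proof}
Theorem \ref{mean}, applied to the weights $(\log p)/L$, gives $\int_U|S|^s\ll L^nT^{-2}$. Together with Lemma \ref{pointwise}, this proves the second claim. It also shows that, for a suitable $C$, the set where $\h_*>L^C$ contributes $O(L^{-1}T^{-2})$. By dyadic summation, it remains to show that for $H\le L^C$ the set
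\[
E=U\cap\{H<\h_*\le2H\}
\]
contributes $O(H^{-1/5}T^{-2})$.

Let $t\in E$. There is $q\ll H^{n^2}$ such that $tQ$ is within $O(H/T^2)$ of a matrix with entries in $q^{-1}\ZZ$. As a function of any one coordinate in $[1,T]$, the phase $e(tQ(x))$ is therefore the product of a $q$-periodic function and a function of total variation $O(H)$. Apply the Siegel--Walfisz theorem and partial summation to each coordinate in turn. We obtain
\[
S(t)=T^{-n}\Bigl(\frac q{\varphi(q)}\Bigr)^n
\sum_{\substack{x\in\ZZ^n\cap T\Omega\\(x_1\cdots x_n,\,q)=1}}e(tQ(x))+O(L^{-4C}).
\]

Let $g_i$ be the moving average of $\mathbf 1_{(a_i,b_i]}$ over windows of length $H^{-4}$. Then $g_i=wg_i$ and $\|\widehat{g_i}\|_1\ll\log2H$. Replacing the condition $x\in T\Omega$ by the weight $\prod_ig_i(x_i/T)$ costs $O(H^{\epsilon-4})$. Now expand each $g_i$ as a Fourier integral, keeping the factor $w$, and write
\[
\mathbf 1_{(x_i,q)=1}=\sum_{r\mid q}\frac{\mu(r)}r\sum_{c\bmod r}e(cx_i/r),
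\]
where $\mu$ is the M\"obius function. The result is a superposition of the sums in Lemma \ref{weyl}, of total mass $O(H^\epsilon)$. Hence
\[
S(t)\ll H^\epsilon\nu_T(2tQ)^{1/2}+H^{\epsilon-4}
\ll H^{\epsilon-1/4}\nu_T(2tQ)^{1/4}+H^{\epsilon-4},
\]
where the last step uses Lemma \ref{height}(2) with a single entry.

Take $b$ to be any non-zero entry of $Q$, so that $E\subset E_{2H}$. We have $\Delta(2\tau Q)\asymp(1+|\tau|)^n$ and $n>8$. So Theorem \ref{bound} applies with $d=1$ and $\beta=1/4$. With Lemma \ref{height}(3), it gives
\[
\int_E|S|\ll(H^{2\epsilon-1/4}+H^{\epsilon-1})\,T^{-2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{L1}
Let $Q$ be irrational. For every fixed $K$,
\[
\int_{-K}^K|S(t)-J(T^2t)|\,dt=o(T^{-2}).
\]
The same holds with $K=T^{2\delta}$ as $T\to\infty$ through admissible values.
\end{proposition}

\begin{proof}
Fix $K$ and $H$. If $|t|\le K$ and $\h_*(t)\le H$, then $2tQ$ is within $O(H/T^2)$ of one of finitely many rational matrices, from a list independent of $T$. A non-zero rational matrix has positive distance from the line $\RR Q$. So for large $T$ the matrix is zero, and $|t|\le cH/T^2$ with $c=c(Q)$.

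By the prime number theorem, $S(\tau/T^2)\to J(\tau)$ boundedly. Hence the range $|t|\le cH/T^2$ contributes $o(T^{-2})$. By Lemma \ref{minor}, the remaining $t$ contribute
\[
\ll_KT^{-2}\Bigl(H^{-1/5}+L^{-1}+\int_{|\tau|>cH}|J|\Bigr).
\]
Let $T\to\infty$ and then $H\to\infty$. This proves the first claim.

For the second, we show that $\h_*(t)>T^{1/10}$ whenever $1\le|t|\le T^{2\delta}$ and $T$ is large and admissible. This suffices, by the case $K=1$, the second part of Lemma \ref{minor}, and the integrability of $J$.

Suppose instead that $\h_*(t)\le T^{1/10}$. Write $\omega=c_2/c_1$, where $c_1,c_2$ are coefficients of $Q$. There are integers $a_i$ and $1\le q_i\le T^{1/10}$ with $2tc_iq_i=a_i+O(T^{-19/10})$. Hence
\[
0<|a_1q_2|\ll T^{3/10},\qquad |\omega a_1q_2-a_2q_1|\ll T^{-9/5}.
\]
Let $a/q$ be a convergent of $\omega$ with $T^{1/2}\le q\le T$. Then
\[
|a\,a_1q_2-q\,a_2q_1|\ll qT^{-9/5}+T^{3/10}/q=o(1).
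\]
This integer must vanish, so $q$ divides $a_1q_2$. That contradicts $0<|a_1q_2|<q$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{shrink}]
Let $I=(\xi,\xi+\eta)$. Let $\mathbf N^*_{I,\Omega}(T)$ count the same vectors as $\mathbf N_{I,\Omega}(T)$, with the weight $\prod_i\log p_i$. The functions in \eqref{selberg} satisfy $|\widehat{\phi^\pm}|\le\eta+1/K$. Fourier inversion and \eqref{thin} therefore give
\[
\mathbf N^*_{I,\Omega}(T)-\mathbf V_{I,\Omega}(T)\ll\frac{T^{n-2}}K+\Bigl(\eta+\frac1K\Bigr)T^n\int_{-K}^K|S(t)-J(T^2t)|\,dt .
\]
For Theorem \ref{main}, let $T\to\infty$ and then $K\to\infty$. For Theorem \ref{shrink}, take $K=T^{2\delta}$. In both cases, Proposition \ref{L1} and the uniform continuity of $\lambda_\Omega$ yield
\begin{equation}\label{weighted}
\mathbf N^*_{I,\Omega}(T)=\bigl(\lambda_\Omega(\xi/T^2)+o(1)\bigr)\,\eta T^{n-2}
\end{equation}
for every box, with the required uniformity.

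To remove the weights, fix $\epsilon>0$ and distinguish three kinds of solutions.
\begin{enumerate}
\item If $\min_ip_i>\epsilon T$, the weight is $(1+o(1))L^n$.
\item If $T^{1/2}<\min_ip_i\le\epsilon T$, the weight is at least $(L/2)^n$. These vectors lie in the dilates of $n$ boxes of volume $\epsilon$. By \eqref{weighted} and \eqref{thin}, their number is $\ll(\epsilon^{1-s}+o(1))\,\eta T^{n-2}L^{-n}$.
\item Suppose that $p_i\le T^{1/2}$ for some $i$. Let $f_i$ be the indicator function of $[1,T^{1/2}]$, and let the other $f_j$ be $1$. Then $|S_f|\le T^{-1/2}$. By \eqref{selberg} with $K=1$ and Theorem \ref{mean}, the number of such solutions is $\ll T^{n-2-(1-s)/2}=o(\eta T^{n-2}L^{-n})$.
\end{enumerate}
All weights are at most $L^n$. Letting $\epsilon\to0$, we obtain \eqref{asym} from \eqref{weighted}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Take $\Omega=(0,1]^n$. The conditions in (1) are clearly necessary. If they hold, then $Q$ vanishes at an interior point of $\Omega$, so $\lambda_\Omega(0)>0$. Now apply Theorems \ref{main} and \ref{shrink} with $\xi$ fixed.

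For (2), pick $y>0$ with $\lambda_\Omega(y)>0$, and apply Theorem \ref{main} with $T=(\xi/y)^{1/2}$. For each $\eta>0$, the interval $(\xi,\xi+\eta)$ meets $Q(\PP^n)$ for all large $\xi$.
\end{proof}

\section{Upper bounds for integrals of the $\alpha$-function}
In this section we prove Theorem \ref{bound}; the argument does not use Sections \ref{passage} and \ref{counting}. Let $R\ge2$ be an integer, and put
\[
\mathcal Y=R^{-2}\ZZ^d\cap[0,1)^d,\qquad g_y=a_Ru(M(y))\quad(y\in\mathcal Y).
\]

\begin{lemma}\label{twopoint}
Let $\mathbf w\in\bigwedge^i\RR^{2D}$ be non-zero and decomposable, with $0\le i\le2D$. For $y,y'\in\mathcal Y$,
\[
\|g_y\mathbf w\|\,\|g_{y'}\mathbf w\|\gg R^{-2D}\Delta\bigl(R^2M(y-y')\bigr)\|\mathbf w\|^2 .
\]
The implied constant does not depend on $R$.
\end{lemma}

\begin{proof}
The matrices $M(y)$ are bounded. After replacing $\mathbf w$ by $u(M(y'))\mathbf w$, we may take the two group elements to be $g=a_Ru(A)$ and $g'=a_R$, where $A=M(y-y')$. Write the points of $\RR^{2D}$ as $(h,x)$. Orthogonal changes of $h$ and of $x$ commute with $a_R$. So we may assume that $A$ is diagonal, with entries $0\le\sigma_j\ll1$. Put
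\[
r_j=\frac R{1+R^2\sigma_j},\qquad\text{so that}\quad Rr_j\gg1 .
\]

Let $W$ be the subspace defined by $\mathbf w$. Let $K$ and $K'$ be the intersections of $W$ with the preimages of the unit ball under $g$ and $g'$. Their $i$-dimensional volumes are constant multiples of $\|\mathbf w\|/\|g\mathbf w\|$ and $\|\mathbf w\|/\|g'\mathbf w\|$. Each set $K\cap(z-K')$ lies in a translate of $2(K\cap K')$. Integrating over $z\in K+K'$, we find that
\[
\vol(K)\vol(K')\ll\vol(K\cap K')\vol(K+K').
\]

On $K$ we have $|h_j|\le R$ and $|x_j+\sigma_jh_j|\le1/R$. On $K'$ we have $|h_j|\le R$ and $|x_j|\le1/R$. Hence
\[
K\cap K'\subset\{|h_j|\ll r_j,\ |x_j|\ll1/R\},\qquad
K+K'\subset\{|h_j|\ll R,\ |x_j|\ll1/r_j\}.
\]
An $i$-dimensional section of a rectangular parallelepiped has volume at most a constant times the product of its $i$ longest sides. In both parallelepipeds, the $h$-sides are the longest, up to constants. Pair the sides of the two in decreasing order. The first $D$ products are the numbers $Rr_j\gg1$, and the last $D$ are the numbers $(Rr_j)^{-1}\ll1$. Therefore, for every $i$,
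\[
\vol(K)\vol(K')\ll\prod_{j=1}^DRr_j=R^{2D}\Delta(R^2A)^{-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{local}
Assume \eqref{hyp}. There is $C_0\ge1$, independent of $R$, such that every $\mathbf w$ as above satisfies
\[
\sum_{y\in\mathcal Y}\|g_y\mathbf w\|^{-\beta}\le C_0R^{\beta D}\|\mathbf w\|^{-\beta}.
\]
\end{lemma}

\begin{proof}
Choose $y'$ minimizing $\|g_{y'}\mathbf w\|$. Lemma \ref{twopoint} then gives
\[
\|g_y\mathbf w\|\gg R^{-D}\Delta\bigl(M(R^2(y-y'))\bigr)^{1/2}\|\mathbf w\|.
\]
The points $R^2(y-y')$ are distinct elements of $\ZZ^d$. The series $\sum_{\tau\in\ZZ^d}\Delta(M(\tau))^{-\beta/2}$ converges by \eqref{hyp}, since bounded perturbations change $\Delta$ by bounded factors.
\end{proof}

The next step is the argument of \cite[Section 5]{EMM} and \cite[Section 8]{HLM}.

\begin{lemma}\label{margulis}
Assume \eqref{hyp}. For sufficiently small $\rho=\rho(R)>0$, the function
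\[
F=\sum_{i=0}^{2D}\rho^{\,i(2D-i)}\alpha_i^\beta
\]
satisfies $\sum_{y\in\mathcal Y}F(g_y\Lambda)\le2C_0R^{\beta D}F(\Lambda)$ for every unimodular lattice $\Lambda$.
\end{lemma}

\begin{proof}
Let $N=N(R)$ bound the norms of all $g_y^{\pm1}$ on all exterior powers. Let $V$ be a $\Lambda$-rational subspace of dimension $i$ with $\cov(V)^{-1}=\alpha_i(\Lambda)$.

Suppose first that every other rational subspace $V'$ of dimension $i$ has $\cov(V')\ge N^2\cov(V)$. Then $g_yV$ realizes $\alpha_i(g_y\Lambda)$ for every $y$. By Lemma \ref{local},
\[
\sum_y\alpha_i(g_y\Lambda)^\beta\le C_0R^{\beta D}\alpha_i(\Lambda)^\beta .
\]

Otherwise, take $V'\ne V$ with $\cov(V')<N^2\cov(V)$, and write $\dim(V+V')=i+j$ with $j\ge1$. By \eqref{submod},
\[
\alpha_i(g_y\Lambda)\le\frac N{\cov(V)}\le\frac{N^2}{(\cov(V)\cov(V'))^{1/2}}
\le N^2\bigl(\alpha_{i-j}(\Lambda)\alpha_{i+j}(\Lambda)\bigr)^{1/2}.
\]
The exponent $i(2D-i)$ exceeds the mean of its values at $i-j$ and $i+j$ by $j^2$. So in this case, for $\rho\le1$,
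\[
\rho^{\,i(2D-i)}\alpha_i(g_y\Lambda)^\beta\le\rho N^{2\beta}F(\Lambda).
\]
Sum over $i$ and $y$, and choose $\rho$ with $(2D+1)R^{2d}N^{2\beta}\rho\le1$.
\end{proof}

Each use of Lemma \ref{margulis} loses a factor $2C_0$. We need it at only $O(\log H)$ scales, because $E_H$ consists of short intervals that are far apart.

\begin{proof}[Proof of Theorem \ref{bound}]
Fix $R$ so large that $(2C_0)^2\le R^\epsilon$. Implied constants may now depend on $R$. Put
\[
F_l(t)=R^{-l\beta D}F\bigl(\Lambda_{R^l}(B+M(t))\bigr)\asymp\nu_{R^l}(B+M(t))^\beta .
\]
The identity $a_Ru(A)=u(R^2A)a_R$ shows that $F_l(t)\asymp F_l(t')$ when $\|t-t'\|\ll R^{-2l}$. It also gives
\[
\Lambda_{R^{l+1}}\bigl(B+M(t+R^{-2l}y)\bigr)=g_y\Lambda_{R^l}(B+M(t)).
\]
Moreover $F_{l+1}\le F_l$, since $\|a_R\mathbf w\|\ge R^{-D}\|\mathbf w\|$ on every exterior power.

Divide $\mathcal K$ into cubes of side $R^{-2l}$, which we call cubes of level $l$. Let $\Sigma_l$ be the sum of $F_l$ over the lower corners of those that meet $E_H^d$. We have $\Sigma_0\ll1$, uniformly in $B$ and $\mathcal K$. By Lemma \ref{margulis},
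\begin{equation}\label{step}
\Sigma_{l+1}\le2C_0\Sigma_l .
\end{equation}
Define $m$ by $R^m\le T<R^{m+1}$. The integral in the theorem is $O(T^{-2d}\Sigma_m)$. Let $l$ be the least integer with $R^l\ge H$. Then $(2C_0)^{2l}\ll H^\epsilon$, so it suffices to prove that $\Sigma_m\ll(2C_0)^{2l}$.

If $m\le2l$, this follows from \eqref{step}. If $m>2l$, then
\[
H/T^2\le R^{-2(m-l)}\le R^{-2l}\le H^{-2}.
\]
By Lemma \ref{height}(3), each cube of level $l$ therefore contains only $O(1)$ cubes of level $m-l$ that meet $E_H^d$. Since $F_{m-l}\le F_l$, and $F_l$ varies by a bounded factor on a cube of level $l$, we get $\Sigma_{m-l}\ll\Sigma_l$. Applying \eqref{step} to the first $l$ and the last $l$ levels completes the proof.
\end{proof}

\appendix
\section{Splitting the variables}

\begin{proof}[Proof of Proposition \ref{split}]
Put $G=Q^{-1}$. As $Q$ is not diagonal, some basis vector $e_l$ is not an eigenvector of $Q$, and hence not of $G$. Both matrices are symmetric, so there are $i,j\ne l$, possibly equal, with $G_{il}Q_{lj}\ne0$.

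Consider the numbers $G_{im}Q_{mj}$ with $m\notin\{i,j\}$. There are at least seven of them, and they are not all zero. If every four of them had sum zero, they would all be equal, and hence zero. So some four have a non-zero sum. Let $Y$ be spanned by the corresponding basis vectors, and $X$ by the others. In block notation, the $(i,j)$ entry of $G_{XY}Q_{YX}$ is non-zero. In particular, (1) holds.

The matrix $G_{XY}Q_{YX}$ is non-zero and has rank at most $4<\dim X$. Therefore
\[
G_{XX}Q_{XX}=\mathrm{Id}-G_{XY}Q_{YX}
\]
is not scalar. Choose $v\in X$ with $G_{XX}Q_{XX}v\notin\RR v$.

Suppose that $z\in\RR v\oplus Y$ satisfies $Q(X_0\oplus Y,z)=0$. Then $Qz$ is orthogonal to $Y$ and to $X_0$, so $Qz=c\,Q_{XX}v\in X$ for some $c\in\RR$. The $X$-component of $z$ is then $c\,G_{XX}Q_{XX}v$. It lies in $\RR v$, which forces $c=0$ and $z=0$. Thus the right kernel in (2) is trivial, and the rank is $5$.
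\end{proof}

\end{document}
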